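# The generating functions of the cubes and of the primes are differentially transcendental

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that none of the series $\sum z^{n^3}$, $\sum\pi(n)z^n$, $\sum p_nz^n$ satisfies an algebraic differential equation. This settles two conjectures from Pak's 2018 ICM survey. Both follow from general criteria, in which a hypothetical equation is transferred to a generalized power series attached to the boundary point $z=1$.

## 1. Introduction

A holomorphic function $f$ is *D-algebraic* if $P(z,f,f',\dots,f^{(m)})=0$ for some nonzero complex polynomial $P$. Otherwise it is *D-transcendental*. Let $p_n$ be the $n$th prime and $\pi(n)$ the number of primes up to $n$.

Jacobi [J] proved that $\sum z^{n^2}$ is D-algebraic. Pak [P, §2.1] conjectured that $\sum z^{n^3}$ is D-transcendental, and that $\sum p_nz^n$ and $\sum\pi(n)z^n$ are too. He described these problems as "unapproachable with existing tools".

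**Previous results.** The three series are known to satisfy no *linear* differential equation with polynomial coefficients. For the cubes this follows from the natural boundary. For the primes it is due to Flajolet, Gerhold and Salvy [FGS]. Their obstructions are natural boundaries, iterated logarithms and negative powers of logarithms, all of which occur for D-algebraic functions.

For nonlinear equations, the gap theorem of Lipshitz and Rubel [LR] allows arbitrary coefficients but requires exponents of superpolynomial growth. Galois-theoretic criteria, such as that of Adamczewski, Dreyfus and Hardouin [ADH], require a functional equation. To my knowledge both conjectures have remained open.

**Theorem 1.** *The following series are D-transcendental:*
$$\sum_{n\ge0}z^{n^d}\quad(d=3,4,\dots),\qquad \sum_{n\ge1}\pi(n)z^n,\qquad \sum_{p\text{ prime}}z^p,\qquad \sum_{n\ge1}p_nz^n .$$

The first assertion is a special case of the next theorem.

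**Theorem 2.** *Let $c>3/2$, $c\neq2$. Let $h$ be a positive $C^\infty$ function on a half-line such that*
$$\lim_{x\to+\infty}\frac{x^jh^{(j)}(x)}{h(x)}=c(c-1)\cdots(c-j+1)\qquad(j\ge1).\tag{1}$$
*Let $n_k$ be nonnegative integers with $n_k=h(k)\big(1+o(k^{-3/2})\big)$, and let $(a_k)$ be a nonzero periodic sequence. Then $\sum a_kz^{n_k}$ is D-transcendental.*

This covers all polynomial exponents of degree at least $3$, the exponents $\lfloor k^c\rfloor$, and any exponents $k^3+o(k^{3/2})$. By Jacobi's theorem, $c=2$ must be excluded. Unlike [LR], we do not treat arbitrary coefficients.

The assertions about primes follow from a second criterion. It uses an algebra $\mathcal A(\Sigma)$, defined in §3, of holomorphic functions on a sector that have Gevrey expansions in $1/w$ and $(\log w)/w$.

**Theorem 3.** *Let $\alpha>0$ and $V\in\mathcal A(\Sigma)$. Suppose that, as $n\to\infty$,*
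$$b_n=n^{\alpha-1}\Big(V(\log n)+O_K\big((\log n)^{-K}\big)\Big)\quad\text{for every }K.\tag{2}$$
*If $\sum b_nz^n$ is D-algebraic, then $V$ extends to an entire function.*

For example, taking $V=1/w$ and $V=\log w$ shows that $\sum_{n\ge2}z^n/\log n$ and $\sum_{n\ge2}(\log\log n)z^n$ are D-transcendental.

**Method.** We start from the approach of Gontsov and Goryuchkina [GG] to generalized power series solutions. It has two parts.

1. Linearizing the equation along the solution confines the exponents to a finitely generated semigroup. This goes back to Ostrowski [O] and Grigor'ev–Singer [GS].
2. The solution is then treated as a Taylor series in several variables, using Gevrey estimates and the implicit function theorem.

At $z=0$ these ideas give no obstruction for our series, so we apply them at $z=1$. For Theorem 2, a tangential scaling limit gives a generalized series whose exponents are not finitely generated. For Theorem 3, the radial expansion, whose leading terms were used in [FGS], is a Gevrey series in two variables. This lets us carry the equation from the positive real axis to the negative one, where the obstruction appears.

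**Conventions.** We use two standard facts. D-algebraic functions are closed under sums, products, differentiation and composition. Each of them satisfies an equation with constant coefficients [O, Proposition 1].

From now on differential polynomials have constant coefficients, and $P[f]=P(f,f',\dots,f^{(m)})$. We write $e(x)=e^{2\pi ix}$.

## 2. Proof of Theorem 2

### 2.1. Exponents

The first lemma is Ostrowski's [O, Theorem 1]. We include the short proof, which is the linearization used in [GG, §§2–3].

**Lemma 4.** *Let $D(s)=\sum_{j\ge1}d_je^{-\lambda_js}$ converge absolutely for $\operatorname{Re}s>0$, where all $d_j\neq0$ and $0<\lambda_1<\lambda_2<\cdots\to\infty$. If $D$ is D-algebraic, then the $\lambda_j$ lie in a finitely generated additive group.*

*Proof.* By uniqueness of Dirichlet coefficients we may compute formally. Take $P\neq0$ of least total degree with $P[D]=0$. By minimality, the series $(\partial P/\partial y_i)[D]$ are not all zero. Let $\lambda\ge0$ be the least exponent occurring in them, and let $A_i$ be the coefficient of $e^{-\lambda s}$ in the $i$th one. Then $I(x)=\sum A_i(-x)^i$ is a nonzero polynomial.

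For large $j$ we have $\lambda_j>\lambda$ and $I(\lambda_j)\ne0$. Taylor's formula at $D$ gives
$$P\Big[\sum_{i<j}d_ie^{-\lambda_is}\Big]=-d_jI(\lambda_j)e^{-(\lambda+\lambda_j)s}+\text{terms with larger exponents},$$
because the terms of order at least two have exponents at least $2\lambda_j$. Hence $\lambda+\lambda_j\in\mathbb Z\lambda_1+\dots+\mathbb Z\lambda_{j-1}$ for all large $j$. Induction finishes the proof. ∎

**Lemma 5.** *Let $\beta\in\mathbb R\setminus\mathbb Z$, and let $a,q$ be positive integers. The numbers $m^\beta$ with $m\ge1$, $m\equiv a\pmod q$, span an infinite-dimensional space over $\mathbb Q$.*

*Proof.* Suppose not. Dividing by $a^\beta$ shows that the span $K$ of $\{m^\beta:m\ge1,\ m\equiv1\bmod q\}$ is finite-dimensional. It is a subring of $\mathbb R$, hence a number field. It contains $\ell^\beta$ for each of the infinitely many primes $\ell\equiv1\pmod q$.

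The six exponentials theorem [L, Ch. II] says that if $x_1,x_2$ are linearly independent over $\mathbb Q$, and so are $y_1,y_2,y_3$, then some $e^{x_iy_j}$ is transcendental. Applied to $1,\beta$ and the logarithms of three such primes, it shows that $\beta$ is rational.

Write $\beta=u/v$ in lowest terms, with $v\ge2$. Since $\ell^{u/v}\in K$, every ramification index of $K$ above $\ell$ is divisible by $v$. So infinitely many primes ramify in $K$, which is impossible. ∎

### 2.2. The scaling limit

Choose $x_0\ge1$ such that, for $x\ge x_0$, we have $3/2\le xh'/h\le c+1$ and $x^2h''/h$ lies between two positive constants. For integers $N\ge x_0$ put $h_N(x)=h(Nx)/h(N)$. By (1), $h_N(x)\to x^c$ with all derivatives, locally uniformly on $(0,\infty)$. For $Nx\ge x_0$ we also have
$$h_N(x)\le x^{3/2}\quad(x\le1),\qquad h_N(x)\ge x^{3/2}\quad(x\ge1).\tag{3}$$

Write $n_k=h(k)(1+\varepsilon_kk^{-3/2})$, where $\varepsilon_k\to0$. Discarding finitely many terms, we sum only over $k\ge k_0$, where $k_0\ge4x_0$ and $|\varepsilon_k|\le1/2$ for $k\ge k_0$. If $q$ is a period of $(a_k)$, write
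$$a_k=\sum_{\nu\in q^{-1}\mathbb Z/\mathbb Z}\hat a(\nu)e(-\nu k).$$

Put $\Theta(t)=\sum_k a_kn_ke^{-tn_k}$. For $\operatorname{Re}s>0$ define
$$F_N(s)=\frac{1}{N^{1/2}h(N)}\,\Theta\Big(\frac{s-2\pi iN/c}{h(N)}\Big)=N^{-1/2}\sum_k a_k\,y_ke^{-sy_k}e(Ny_k/c),\tag{4}$$
where $y_k=n_k/h(N)$.

**Proposition 6.** *Along a subsequence, $F_N$ converges locally uniformly on $\operatorname{Re}s>0$ to an absolutely convergent series*
$$D(s)=\sum_{\nu\in q^{-1}\mathbb Z,\ \nu>0}d_\nu\exp\big(-\nu^{c/(c-1)}s\big),$$
*in which $d_\nu\neq0$ exactly when $\hat a(\nu)\neq0$.*

*Proof.* The argument is a smoothed form of van der Corput's B-process. Restrict $s$ to a compact set, on which $\operatorname{Re}s\ge2\delta>0$.

*Step 1: smoothing the exponents.* The derivative of $y\mapsto ye^{-sy}e(Ny/c)$ is $O(N(1+y)e^{-2\delta y})$. Put $x=k/N$. Replacing $y_k$ by $h_N(x)$ changes the $k$th term of (4), including the factor $N^{-1/2}$, by
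$$\ll N^{-1}|\varepsilon_k|\,x^{-3/2}h_N(x)\big(1+h_N(x)\big)e^{-\delta h_N(x)}\ll N^{-1}|\varepsilon_k|e^{-k/N}.$$
The last bound uses (3). The sum of these errors tends to $0$.

*Step 2: a uniform dyadic bound.* Choose $\chi\in C_c^\infty((1/2,2))$ with $\sum_{X\in2^{\mathbb Z}}\chi(x/X)=1$ for $x>0$. Then $F_N=\sum_XS_{N,X}+o(1)$, where
$$S_{N,X}=N^{-1/2}\sum_{k\ge k_0}a_k\,\omega(k/N)\,e\big(Nh_N(k/N)/c\big),\qquad \omega(x)=\chi(x/X)h_N(x)e^{-sh_N(x)}.$$
We claim that, uniformly in $N$,
$$S_{N,X}\ll\min(X,X^{-1}).\tag{5}$$

We may assume $NX/2\ge x_0$, since otherwise the sum is empty. Put $H=h_N(X)$. On $[X/2,2X]$ we have $h_N\asymp H$, $h_N'\asymp H/X$ and $h_N''\asymp H/X^2$. The supremum and total variation of $\omega$ are therefore $O(He^{-\delta'H})$ for some $\delta'>0$.

Van der Corput's test [GK, Theorem 2.2] states that, if $\psi$ is real and $\psi''\asymp\lambda$ on an interval $I$, then
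$$\sum_{k\in I}e(\psi(k))\ll(|I|+1)\lambda^{1/2}+\lambda^{-1/2}.$$
Apply it to $\psi(k)=Nh_N(k/N)/c-\nu k$ on subintervals of $[NX/2,2NX]$, with $\lambda=H/(NX^2)$. Partial summation gives
$$S_{N,X}\ll\big(H^{3/2}+XH^{1/2}\big)e^{-\delta'H}.$$
By (3), $H\le X$ when $X\le1$, and $H\ge X$ when $X\ge1$. This proves (5).

*Step 3: the limit of one piece.* Fix $X$. For large $N$, Poisson summation gives
$$S_{N,X}=\sum_{\nu\in q^{-1}\mathbb Z}\hat a(\nu)\,N^{1/2}\int\omega(x)\,e\big(N\Phi_{N,\nu}(x)\big)\,dx,\qquad\Phi_{N,\nu}(x)=\frac{h_N(x)}c-\nu x.$$

Suppose $\nu\notin[(X/4)^{c-1},(4X)^{c-1}]$. Then $|\Phi'_{N,\nu}|\gg_X1+|\nu|$ on $[X/2,2X]$, and the higher derivatives of the phase are bounded independently of $N$ and $\nu$. Two integrations by parts bound the corresponding term by $O_X(N^{-3/2}(1+|\nu|)^{-2})$. These terms contribute $o(1)$ in total, and only finitely many terms remain.

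For fixed $\nu>0$ and large $N$, the phase has a unique critical point $x_{N,\nu}$, which tends to $x_\nu=\nu^{1/(c-1)}$. The phases and amplitudes converge with all derivatives, and the limiting critical point is nondegenerate. The stationary phase formula [H, Theorem 7.7.5] therefore gives
$$N^{1/2}\int\omega\,e(N\Phi_{N,\nu})\,dx=u_{N,\nu}\,\frac{\chi(x_\nu/X)\,x_\nu^c\,e^{-sx_\nu^c}}{\sqrt{(c-1)x_\nu^{c-2}}}+o(1).$$
Here $u_{N,\nu}=e\big(N\Phi_{N,\nu}(x_{N,\nu})+\frac18\big)$ has modulus one and does not depend on $X$ or $s$.

By a diagonal argument, choose a subsequence along which $u_{N,\nu}\to u_\nu$ for every $\nu>0$. By (5) we may sum the limits over $X$. This proves the proposition, with
$$d_\nu=\hat a(\nu)\,u_\nu\,(c-1)^{-1/2}x_\nu^{1+c/2}.\qquad∎$$

### 2.3. Passing the equation to the limit

Suppose $\sum a_kz^{n_k}$ is D-algebraic. Then $P[\Theta]=0$ for some $P\ne0$. By (4), $F_N(s)=\alpha_N\Theta(\beta_Ns+\gamma_N)$ with $\alpha_N\beta_N\neq0$. Hence $P_N[F_N]=0$, where $P_N$ is obtained from $P$ by rescaling each variable.

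The $P_N$ all have the same monomials. Normalize each so that its largest coefficient has modulus $1$. Along a further subsequence, $P_N\to P_\infty\neq0$. Locally uniform convergence of holomorphic functions implies convergence of their derivatives, so $P_\infty[D]=0$.

By Lemma 4, the exponents of $D$ span a finite-dimensional space over $\mathbb Q$. They include $(m/q)^\beta$ for all positive $m$ in some residue class modulo $q$, where $\beta=c/(c-1)\in(1,3)\setminus\{2\}$. This contradicts Lemma 5 and proves Theorem 2. ∎

## 3. A Gevrey algebra in two variables

Fix any $R\ge3$ and set
$$\Sigma=\Big\{|w|>R,\ -\frac{\pi}{16}<\arg w<\frac{17\pi}{16}\Big\},\qquad\mathbb H=\{\operatorname{Im}w>R\}\subset\Sigma .$$
We use the corresponding branch of $\log w$. Put
$$\zeta(w)=\Big(\frac1w,\frac{\log w}w\Big)\in\mathbb C^2,\qquad\|(\xi,\eta)\|_n=n|\xi|+|\eta|.$$

**Definition.** Let $\Omega$ be $\Sigma$ or $\mathbb H$. A bounded holomorphic function $g$ on $\Omega$ belongs to $\mathcal G(\Omega)$ if there is $A\ge1$ with the following property. For every integer $n\ge1$ there is a holomorphic function $G_n$ on the ball $\|\zeta\|_n<1/A$ such that $|G_n|\le A^n$ and
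$$|g(w)-G_n(\zeta(w))|\le\big(A\|\zeta(w)\|_n\big)^n\tag{6}$$
whenever $w\in\Omega$ and $\zeta(w)$ lies in the ball. We put $\mathcal A(\Omega)=\bigcup_{j\ge0}w^j\mathcal G(\Omega)$.

The constant $A$ can always be increased. Adding and multiplying approximants shows that $\mathcal G(\Omega)$ is a $\mathbb C$-algebra. It contains $1/w$ and $(\log w)/w$. Hence $\mathcal A(\Omega)$ is an algebra containing $w^{\pm1}$ and $\log w$.

We will use Cauchy's inequality on complex lines through $0$, in the following form:

**(C)** If $G$ is holomorphic and $|G|\le M$ on the open unit ball of a norm $q$ on $\mathbb C^2$, then the homogeneous part of $G$ of degree $k$ is bounded by $Mq(\zeta)^k$ on all of $\mathbb C^2$.

Let $\mathcal R=\mathbb C[\log w]((1/w))$, with its natural derivation. For $\hat g=\sum_kg_k(\log w)w^{-k}\in\mathcal R$, we write $g\sim\hat g$ if
$$g(w)-\sum_{k\le K}g_k(\log w)w^{-k}=o(|w|^{-K})\quad\text{for every }K,$$
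uniformly as $w\to\infty$ in the region considered. Such expansions are unique, and they can be added and multiplied. If $\hat g\neq0$, then $|g(w)|\ge|w|^{-C}$ for some $C$ and all large $w$.

The next lemma is a variant of Watson's uniqueness theorem.

**Lemma 7.** *Every $g\in\mathcal A(\Omega)$ has an expansion $\hat g\in\mathcal R$. If $\hat g=0$, then $g=0$.*

*Proof.* We may assume $g\in\mathcal G(\Omega)$. Let $G_{n,k}$ be the homogeneous parts of $G_n$. By (6) and (C), whenever $A\|\zeta(w)\|_n\le1/2$,
$$\Big|g(w)-\sum_{k<n}G_{n,k}(1,\log w)\,w^{-k}\Big|\le3\big(A^2\|\zeta(w)\|_n\big)^n.\tag{7}$$
For fixed $n$ the right side is $o(|w|^{1-n})$. Hence the polynomials $G_{n,k}(1,\cdot)$ do not depend on $n>k$, and they define $\hat g$.

If $\hat g=0$, the sum in (7) vanishes for every $n$. Taking $n=\lfloor|w|/(4A^2)\rfloor$ gives $|g(w)|\le3\cdot2^{-n}$ for large $w$. A bounded holomorphic function on a half-plane that is $O(e^{-\varepsilon|w|})$ vanishes identically. ∎

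Call a continuous function $\kappa$ on $\mathbb R$ a *kernel* if $\kappa(v)=O(e^{-\varepsilon|v|})$ for some $\varepsilon>0$. Define
$$\kappa*\hat g=\sum_{j\ge0}\frac{\hat g^{(j)}}{j!}\int_{\mathbb R}v^j\kappa(v)\,dv\in\mathcal R .$$

**Lemma 8.** *Let $g\in\mathcal A(\Sigma)$ and let $\kappa$ be a kernel.*

*(a) As $w\to\infty$, we have $\int_Ig(w+v)\kappa(v)\,dv\sim\kappa*\hat g$, uniformly over real intervals $I\supset[-|w|^{1/2},|w|^{1/2}]$ with $w+I\subset\Sigma$.*

*(b) The function $\tilde g(w)=\int_{\mathbb R}g(w+v)\kappa(v)\,dv$ belongs to $\mathcal A(\mathbb H)$.*

*Proof.* (a) Since $g$ is polynomially bounded, the range $|v|>|w|^{1/2}$ contributes $O(|w|^{-K})$ for every $K$. In the remaining range, replace $g$ by a partial sum of $\hat g$ and expand that sum by Taylor's formula in $v$. Then extend the moment integrals to $\mathbb R$. With enough terms, each error is $O(|w|^{-K})$ for any prescribed $K$.

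(b) Expanding $(w+v)^j$ by the binomial theorem reduces the claim to $g\in\mathcal G(\Sigma)$, because each $v^i\kappa(v)$ is a kernel. In that case $\tilde g$ is bounded and holomorphic on $\mathbb H$. Define
$$\tau_v(\xi,\eta)=\Big(\frac{\xi}{1+v\xi},\ \frac{\eta+\xi\log(1+v\xi)}{1+v\xi}\Big),\qquad q=q(\zeta)=4A\Big(1+\frac{|v|}n\Big)\|\zeta\|_n .$$
If $q<1$, then $|v\xi|<1/4$ and $\|\tau_v\zeta\|_n\le2\|\zeta\|_n<1/A$. If moreover $\zeta=\zeta(w)$ with $w\in\mathbb H$, then $\tau_v\zeta=\zeta(w+v)$.

Thus $G_n\circ\tau_v$ is holomorphic and bounded by $A^n$ on the ball $q<1$. Let $J_{n,v}$ be its Taylor polynomial of degree less than $n$. By (C),
$$|J_{n,v}(\zeta)|\le nA^n\max(1,q)^n\qquad(\zeta\in\mathbb C^2).\tag{8}$$

Now take $\zeta=\zeta(w)$ with $w\in\mathbb H$, and consider $|g(w+v)-J_{n,v}(\zeta)|$. If $q\le1/2$, it is at most $3A^nq^n$, by (6) and (C). If $q>1/2$, it is at most $(\sup|g|+nA^n)(2q)^n$, by (8). In both cases
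$$|g(w+v)-J_{n,v}(\zeta(w))|\le(A_1q)^n,\tag{9}$$
with $A_1$ independent of $n,v,w$.

Since $\int|v|^ne^{-\varepsilon|v|}dv=2\,n!\,\varepsilon^{-n-1}$, there is a constant $A_2$ with $\int(1+|v|/n)^n|\kappa(v)|\,dv\le A_2^n$. Put $\tilde G_n=\int J_{n,v}\,\kappa(v)\,dv$, a polynomial in $\zeta$. By (8), $|\tilde G_n|\le n(AA_2)^n$ on $\|\zeta\|_n<1/(4A)$. By (9),
$$|\tilde g(w)-\tilde G_n(\zeta(w))|\le\big(4AA_1A_2\|\zeta(w)\|_n\big)^n .$$
Hence $\tilde g\in\mathcal G(\mathbb H)$. ∎

## 4. Proof of Theorem 3

Assume that $\sum b_nz^n$ is D-algebraic. Put
$$\kappa(v)=\exp(\alpha v-e^v),\qquad\kappa_j=(-1)^j\kappa^{(j)},\qquad\hat\phi=\kappa*\hat V .$$
Each $\kappa_j$ is $O(e^{-\alpha|v|})$ on $\mathbb R$. Integration by parts in the moments gives $\kappa_j*\hat V=\hat\phi^{(j)}$.

### Step 1. The formal series $\hat\phi$ satisfies an equation

The function
$$f(L)=e^{-\alpha L}\sum_{n\ge1}b_n\exp(-ne^{-L})$$
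is D-algebraic, and
$$f^{(j)}(L)=\sum_{n\ge1}b_nn^{-\alpha}\kappa_j(\log n-L).$$

Let $L\to+\infty$. The terms with $|\log n-L|>L/2$ contribute $O(L^Ce^{-\alpha L/2})$. In the other terms, (2) lets us replace $b_nn^{-\alpha}$ by $V(\log n)/n$, with total error $O(L^{-K})$ for every $K$.

In this range the function $x^{-1}V(\log x)\kappa_j(\log x-L)$ is $O(L^Cx^{-1})$, and its derivative is $O(L^Cx^{-2})$. Replacing the sum by an integral therefore costs $O(L^Ce^{-L/2})$. So, for every $K$,
$$f^{(j)}(L)=\int_{-L/2}^{L/2}V(L+v)\kappa_j(v)\,dv+O(L^{-K}).$$
By Lemma 8(a), $f^{(j)}\sim\hat\phi^{(j)}$. Thus $\hat\phi$ satisfies every equation that $f$ does.

Among nonzero $P$ with $P[\hat\phi]=0$, choose one of least total degree. Let $m$ be its order, and put $S=\partial P/\partial y_m$. Differentiating $P[\hat\phi]=0$ and using minimality, we obtain
$$S[\hat\phi]\,\hat\phi^{(m+1)}=Q[\hat\phi],\qquad S[\hat\phi]\neq0,\qquad S,Q\in\mathbb C[y_0,\dots,y_m].\tag{10}$$

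### Step 2. An entire solution

For $L\in\mathbb H$ put
$$\phi(L)=\int_{\mathbb R}V(L+v)\kappa(v)\,dv.$$
Integration by parts gives $\phi^{(j)}(L)=\int V(L+v)\kappa_j(v)\,dv$. By Lemma 8, $\phi^{(j)}$ lies in $\mathcal A(\mathbb H)$ and has expansion $\hat\phi^{(j)}$. Lemma 7 and (10) now give the exact equation
$$S[\phi]\,\phi^{(m+1)}=Q[\phi].\tag{11}$$

For real $\theta$, take a path $\gamma_\theta$ in $\Sigma$ that comes from $-\infty$ along $\operatorname{Im}w=R+1$ and goes to $+\infty$ along $\operatorname{Im}w=\theta$. We have
$$|\kappa(x+iy)|=\exp(\alpha x-e^x\cos y).$$
Hence $\int_{\gamma_\theta}V(w)\kappa(w-L)\,dw$ is holomorphic in the strip $|\operatorname{Im}L-\theta|<\pi/2$. By Cauchy's theorem these functions agree on overlaps, and they agree with $\phi$ in $\mathbb H$. So $\phi$ extends to an entire function, and (11) holds on $\mathbb C$.

### Step 3. The equation forces polynomial growth to the left

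We claim that, for each $Y>0$,
$$\phi(L)=O(|L|^C)\qquad(\operatorname{Re}L\to-\infty,\ |\operatorname{Im}L|\le Y).\tag{12}$$
The argument adapts a principle familiar from Gevrey asymptotics (compare [RS]): distinct solutions with the same nondegenerate expansion cannot be doubly exponentially close.

Fix $\rho\ge2$ and let $X\to+\infty$. Let $D_t$ be the closed disc of radius $t$ centred at $-X+i(R+3)$. Define
$$\psi(L)=\int_{-\infty}^{X/2}V(L+v)\kappa(v)\,dv,\qquad B=\phi-\psi .$$
For large $X$ and $L$ near $D_{\rho+1}$, all the points $L+v$ in this integral lie in $\Sigma$, so $\psi$ is holomorphic there. Lemma 8(a) and Cauchy's estimates give
$$\psi^{(j)}\sim\hat\phi^{(j)}\quad\text{uniformly on }D_\rho\text{ as }X\to\infty.\tag{13}$$

On $D_2\subset\mathbb H$ we have
$$B(L)=\int_{X/2}^\infty V(L+v)\kappa(v)\,dv=O\big(\exp(-e^{X/3})\big).$$
Put $\Lambda=e^{X/4}$. For large $X$, Cauchy's estimates give
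$$|B^{(j)}|\le e^{-\Lambda}\quad\text{on }D_1\qquad(0\le j\le m+1).\tag{14}$$

Let $M(t)=\max_{D_t}|B^{(m+1)}|$. Suppose that $M(\rho)\ge1$ for arbitrarily large $X$. For each such $X$ choose $r\in(1,\rho]$ with $M(r)=1$. Hadamard's three-circles theorem and (14) give
$$M(t)\le(t/r)^{\Lambda/\log r}\qquad(1\le t\le r).$$
Consequently
$$\int_0^rM(t)\,dt\le e^{-\Lambda}+\frac{r\log r}{\Lambda}=O_\rho(\Lambda^{-1}).$$

Integrating repeatedly along radii, and using (14) at the centre, we find that $B^{(j)}=O_\rho(e^{-X/4})$ on $D_r$ for $0\le j\le m$. By (13), $\phi^{(j)}\sim\hat\phi^{(j)}$ on $D_r$ for these $j$.

Equation (11) can be written as
$$S[\phi]\,B^{(m+1)}=Q[\phi]-S[\phi]\,\psi^{(m+1)}.$$
The polynomials $S$ and $Q$ involve only derivatives of order at most $m$. By (10) and (13), the right side is therefore $O(X^{-K})$ on $D_r$ for every $K$. Since $S[\hat\phi]\neq0$, we also have $|S[\phi]|\ge X^{-C}$ on $D_r$. Hence $M(r)\to0$, contradicting $M(r)=1$.

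Thus $M(\rho)<1$ for all large $X$. Integrating along radii gives $B=O_\rho(1)$ on $D_\rho$, and (13) then gives $\phi=O(X^C)$ there. Since $\rho$ is arbitrary, (12) follows.

### Step 4. Recovering $V$

Let $\mathcal H$ be the Hankel contour that comes from $-\infty$ below the negative axis, follows the unit circle counterclockwise, and returns to $-\infty$. By (12), the integral
$$W(w)=\frac1{2\pi i}\int_{\mathcal H}e^\sigma\sigma^{-\alpha}\phi(w-\log\sigma)\,d\sigma$$
converges locally uniformly for $w\in\mathbb C$. So $W$ is entire.

Fix $w\in\mathbb H$. For $\sigma>0$, the substitution $\sigma x=e^v$ gives
$$\int_0^\infty x^{\alpha-1}V(w+\log x)\,e^{-\sigma x}\,dx=\sigma^{-\alpha}\phi(w-\log\sigma).$$
By analytic continuation this holds for $\operatorname{Re}\sigma>0$. The function $x^{\alpha-1}V(w+\log x)$ is smooth at $x=1$, so Laplace inversion there yields
$$V(w)=\lim_{T\to\infty}\frac1{2\pi i}\int_{2-iT}^{2+iT}e^\sigma\sigma^{-\alpha}\phi(w-\log\sigma)\,d\sigma .$$

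By (12), $\sigma^{-\alpha}\phi(w-\log\sigma)\to0$ uniformly as $|\sigma|\to\infty$ with $|\arg\sigma|\le\pi$. Jordan's lemma lets us deform the line into $\mathcal H$. Hence $V=W$ on $\mathbb H$, and therefore on $\Sigma$. This proves Theorem 3. ∎

## 5. Proof of Theorem 1

The series $\sum z^{n^d}$ are covered by Theorem 2 with $h(x)=x^d$. For the others, the only arithmetic input is the prime number theorem in the form [MV, Theorem 6.9]
$$\pi(x)=\operatorname{li}(x)+O_K\big(x(\log x)^{-K}\big)\quad\text{for every }K.\tag{15}$$

### 5.1. The prime counting function

For $u\ne0$ with $-\pi/8<\arg u<9\pi/8$, define
$$T(u)=\int_0^{\infty e^{-i\pi/4}}\frac{e^{-t}\,dt}{1-t/u},\qquad E(u)=\frac{e^uT(u)}u=\int_0^{\infty e^{-i\pi/4}}\frac{e^{u-t}}{u-t}\,dt .$$
On the last integrand $\partial_u=-\partial_t$, so $E'(u)=e^u/u$. Hence $E(\log x)-\operatorname{li}(x)$ is constant for $x>1$.

Put $T_n(\xi)=\sum_{k<n}k!\,\xi^k$. On the path of integration, $|1-t/u|\ge\sin(\pi/8)$. Expanding the geometric series with remainder gives
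$$|T(u)-T_n(1/u)|\le\frac{n!\,2^{(n+1)/2}}{\sin(\pi/8)\,|u|^n}\le\Big(\frac{6n}{|u|}\Big)^n.\tag{16}$$
Since $k!\le n^{k-1}$ for $1\le k<n$, we also have
$$|T_n(\xi)-1|\le2|\xi|\qquad(n|\xi|\le1/2).\tag{17}$$
Thus $T\in\mathcal G(\Sigma)$, and so $V_1(w)=T(w)/w\in\mathcal A(\Sigma)$.

By (15), the sequence $b_n=\pi(n)$ satisfies (2) with $\alpha=2$ and $V=V_1$. The identity $E'(w)=e^w/w$ says that $w(V_1'+V_1)=1$, which no entire function satisfies. By Theorem 3, $\sum\pi(n)z^n$ is D-transcendental. So is $\sum_pz^p=(1-z)\sum\pi(n)z^n$.

### 5.2. The $n$th prime

*Inverting $E$.* We solve $E(U)=e^w$ in the form $U=w+\log w+y$. For $|y|<1$ and $\zeta=(\xi,\eta)$ put
$$\Psi_w(y)=\log\Big(1+\frac{\log w+y}w\Big)-\log T(w+\log w+y),$$
$$\Psi_{n,\zeta}(y)=\log(1+\eta+\xi y)-\log T_n\Big(\frac\xi{1+\eta+\xi y}\Big),$$
using principal logarithms near $1$. By the definition of $E$,
$$E(w+\log w+y)=e^w\exp\big(y-\Psi_w(y)\big).\tag{18}$$

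Take $R$ and $A$ to be large absolute constants, and let $w\in\Sigma$ and $\|\zeta\|_n<1/A$. By (16) with $n=1$, and by (17), both maps send $|y|<1$ holomorphically into $|y|\le1/8$. By Cauchy's estimate, both are contractions of the disc $|y|\le1/2$ with constant $1/4$.

Their fixed points $y(w)$ and $y_n(\zeta)$ are uniform limits of iterates, so they are holomorphic in $w$ and $\zeta$ respectively. When $\|\zeta(w)\|_n<1/A$, (16) gives
$$|y(w)-y_n(\zeta(w))|\le\frac43\sup_{|y|\le1/2}\big|\Psi_w(y)-\Psi_{n,\zeta(w)}(y)\big|\le3\Big(\frac{12n}{|w|}\Big)^n .$$
Therefore $e^{y(w)}\in\mathcal G(\Sigma)$, with approximants $e^{y_n}$, and
$$V_2(w)=we^{y(w)}\in\mathcal A(\Sigma).$$

*Comparison with $p_n$.* Let $w=\log n$ and $y^*=\log\big(p_n/(n\log n)\big)$. Then $y^*\to0$ as $n\to\infty$. Applying (15) at $x=p_n$ gives $E(\log p_n)=n(1+O(w^{-K}))$ for every $K$.

By (18), and since $|y^*-\Psi_w(y^*)|<1$, we get $y^*-\Psi_w(y^*)=O(w^{-K})$. The contraction property then gives $y^*-y(w)=O(w^{-K})$. So $b_n=p_n=nwe^{y^*}$ satisfies (2) with $\alpha=2$ and $V=V_2$.

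*The function $V_2$ is not entire.* Put $U=w+\log w+y(w)$. Then $e^U=e^wV_2$, and $E(U)=e^w$ by (18). Differentiating these identities gives
$$U'=e^{w-U}U,\qquad U=V_2'+V_2 .$$

Suppose $V_2$ extends to an entire function. Then so does $U$, and the first equation holds on $\mathbb C$. As $U\not\equiv0$, that equation shows that $U$ has no zeros. Write $U=e^Z$ with $Z$ entire. The equation becomes $Z'\exp(e^Z)=e^w$. Hence
$$H(Z(w))=e^w$$
for a suitable primitive $H$ of $\exp(e^z)$.

The function $H$ is transcendental entire, and $H(z+2\pi i)=H(z)+2\pi i$. By Picard's great theorem it takes at least one of the values $0$ and $2\pi i$ infinitely often. In either case it has infinitely many zeros. Since $e^w\ne0$, the entire function $Z$ omits all these zeros, so $Z$ is constant by Picard's little theorem. This contradicts $H(Z(w))=e^w$.

By Theorem 3, $\sum p_nz^n$ is D-transcendental. This completes the proof of Theorem 1. ∎
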